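# Marked length spectrum rigidity for all negatively curved piecewise Riemannian metrics on Fuchsian buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two negatively curved piecewise Riemannian metrics on a compact quotient of a Fuchsian building are isometric if they have the same marked length spectrum. Constantine and Lafont conjectured this. They proved it when one metric is piecewise hyperbolic with non-singular vertices and the other satisfies a one-sided curvature bound.

## 1. Introduction

Let $W$ be the reflection group of a compact convex hyperbolic polygon whose angles are submultiples of $\pi$, and let $\Sigma$ be the corresponding tessellation of $\mathbb H^2$. Let $\Delta$ be a thick Fuchsian building of type $W$, so that every edge of type $s$ lies in a fixed finite number $n_s\ge3$ of chambers. Let $\Gamma$ act on $\Delta$ properly and cocompactly by type-preserving automorphisms.

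Following [CL], let $\mathcal M_{neg}$ be the set of $\Gamma$-invariant length metrics on $\Delta$ of the following kind.

* Each closed chamber is a smooth Riemannian polygon of negative curvature with geodesic sides. Its angles lie in $(0,\pi)$, as they do for any Riemannian metric on a convex polygon. Chambers are glued by isometries of their sides.
* Gromov's link condition holds: in the angular metric, every embedded cycle in a vertex link has length at least $2\pi$.

Such a metric is CAT$(-1)$ after rescaling. Put $\ell_g(\gamma)=\inf_x d_g(x,\gamma x)$. For a free action, $\ell_g$ is the marked length spectrum of $\Delta/\Gamma$.

**Previous results.** Marked length spectrum rigidity is due to Croke [Cr] and Otal [O1] for negatively curved surfaces, and to Hersonsky and Paulin [HP] for such surfaces with cone points. Wu [Wu] proved it for simple thick surface amalgams whose metrics are smooth across the gluing curves.

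For Fuchsian buildings, the best result I know is that of Constantine and Lafont [CL, Main Theorem and Theorem 1.1]. They call a vertex *non-singular* if every apartment through it has total angle $2\pi$ there. For free actions, they show that $\ell_{g_0}=\ell_{g_1}$ implies isometry provided that

* $g_0$ has curvature $\equiv-1$ and only non-singular vertices, and
* $g_1$ either has curvature $\le-1$, or has curvature in $[-1,0)$ and only non-singular vertices.

Thus $g_0$ ranges over a finite-dimensional family. They conjecture that rigidity holds for all pairs in $\mathcal M_{neg}$. The later volume rigidity theorem of Constantine, Shrestha and Wu [CSW] takes marked length spectrum rigidity as a hypothesis, and for buildings relies on [CL].

We prove the conjecture.

**Theorem A.** *Let $g_0,g_1\in\mathcal M_{neg}$ satisfy $\ell_{g_0}=\ell_{g_1}$. Then there is a $\Gamma$-equivariant isometry $(\Delta,g_0)\to(\Delta,g_1)$ that maps every cell to itself. In particular, for a free action, the two metrics on $\Delta/\Gamma$ differ by an isometry homotopic to the identity.*

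Both metrics may have variable curvature and singular vertices. No smoothness across edges is assumed, and $\Gamma$ may have torsion.

Xie's theorem ([Xi]; see [CL, Theorem 2.1]) says that an isomorphism between uniform lattices of two Fuchsian buildings is induced by an equivariant homeomorphism. By thickness, such a homeomorphism preserves cells. Pulling back one metric gives the following.

**Corollary B.** *Consider two compact quotients of thick Fuchsian buildings by free actions, each with a metric of class $\mathcal M_{neg}$. Every isomorphism of their fundamental groups that preserves the marked length spectrum is induced by an isometry.*

**Outline.** Equal length spectra give equal cross ratios at infinity, and one would like to apply Otal's argument in each apartment. However, apartments need not be convex. For example, in a link $K_{3,3}$, give the three edges at one vertex length $\pi/2-\varepsilon$ and all other edges length $\pi/2+\varepsilon$. The link condition holds, but a $4$-cycle avoiding that vertex has a shortcut of length $\pi-2\varepsilon$. So the cross ratio of the building need not restrict to that of an apartment.

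The main step, in Sections 3 and 4, recovers every singular vertex from the cross ratio of the building. Section 5 deduces that the *intrinsic* cross ratios of each apartment agree. Apartments need not be periodic, so Section 6 carries out Otal's angle argument on average over all apartments.

## 2. Preliminaries

Rescale both metrics by the same factor so that $X=(\Delta,g_0)$ and $Y=(\Delta,g_1)$ are CAT$(-1)$. We use the standard theory of such spaces [BH]. Both are proper and geodesically complete. They have a common compactification $\bar\Delta=\Delta\cup\partial$, in which each apartment $A$ closes up to a disc with boundary circle $\partial A$.

### Apartments

Let $\mathcal I$ be the set of type-preserving maps $\iota:\Sigma\to\Delta$ that preserve the Weyl distance between chambers. Apartments are the images of these maps. They are convex for the standard hyperbolic metric of $\Delta$.

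Any Weyl-distance-preserving map defined on a set of chambers of $\Sigma$ extends to an element of $\mathcal I$ [AB, Theorem 5.73]. Together with the building axioms, this gives:

**(E)** Let $\iota\in\mathcal I$, let $H\subset\Sigma$ be a half-plane bounded by a wall, and let $e$ be an edge of that wall. Every chamber containing $\iota(e)$ lies in the image of some $\iota'\in\mathcal I$ with $\iota'=\iota$ on $H$.

By thickness, (E) and convexity, every closed half-apartment is the intersection of its apartment with another one. Hence:

**(S)** Two points that lie in exactly the same apartments lie in the same open cell. For chambers $C\ne C'$, some apartment contains $C$ but not $C'$.

### Links

For a point $x$ of $X$ or $Y$, let $L_x$ be its link with the angular length metric. It is a finite connected graph without leaves, of girth at least $2\pi$. At a vertex it is a thick generalized $m$-gon.

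Call two points *antipodal* if their distance is at least $\pi$, and call a path *reduced* if it is locally injective. The girth bound has three consequences:

* reduced paths of length at most $\pi$ are shortest;
* open balls of radius $\pi$ are trees;
* distinct shortest paths of length $\pi$ with the same endpoints meet only at those endpoints.

**Lemma 2.1.**

(a) *A point of $L_x$ is determined by its set of antipodes.*

(b) *If $q$ is antipodal to an interior point of a reduced path, then every point near $q$ has an antipode on that path.*

(c) *Let $a,b$ be non-constant compact reduced paths with $d(a(s),b(t))>\pi$ for some $s,t$. Then an endpoint of one of them is antipodal to an interior point of the other.*

*Proof.* (a) If $0<d(p,p')<\pi$, extend the shortest path from $p$ to $p'$ to length $\pi$. Its end is antipodal to $p$ but not to $p'$. If $d(p,p')\ge\pi$, use $p'$ itself.

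(b) Let $p$ be the interior point. We may assume $d(p,q)=\pi$. Move $q$ a small distance $r$ along some germ, and move $p$ the same distance in either direction along the path. If both resulting distances were less than $\pi$, two shortest paths from $q$ to $p$ would have the same initial germ and different final germs. This is impossible.

(c) Suppose not. Parametrize $a,b$ by arc length on $[0,l]$ and $[0,l']$, with $l\ge l'$. Lift $a$ to a path $\tilde a$ in the universal covering tree. The interior of $a$ lies in the open $\pi$-ball about $b(0)$. So $b$ has a lift $\tilde b$ with $d(\tilde a(s),\tilde b(0))\le\pi$ for all $s$. This function of $s$ has the form $\mathrm{const}+|s-s_0|$, and therefore
$$d(\tilde a(s),\tilde b(t))\le\pi-\min(s,l-s)+t .$$
There is an analogous inequality for each of the other three endpoints. If $l=l'$, the four inequalities give $d(a(s),b(t))\le\pi$ everywhere, a contradiction.

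If $l>l'$, the lifts of $b$ obtained from $b(0)$ and from $b(l')$ both have their midpoint at distance less than $\pi$ from $\tilde a(l/2)$. They therefore coincide. Thus $d(\tilde a(s),\tilde b(t))\le\pi$ for $t=0,l'$, and by convexity for all $t$. This is again a contradiction. ∎

Call a vertex $v$ *singular* if $\operatorname{diam}L_v>\pi$. The next lemma is known (compare [BB] and [CL, Lemma 4.1]).

**Lemma 2.2.** *If a generalized $m$-gon $L_v$ has diameter at most $\pi$, then all its edges have length $\pi/m$.*

*Proof.* If $d(p,q)=\pi$, every germ at either point begins a shortest path to the other. These paths pair the germs at $p$ with those at $q$, so antipodal points have equal valence.

Let $p,q$ be antipodal vertices, $e$ an edge at $p$, and $e'$ an edge at $q$ not paired with $e$. Slide the shortest path from $p$ through $e$ to $q$ forward into $e'$. Its two ends must reach their next vertices simultaneously, so $e$ and $e'$ have equal length. Since valences are at least $3$, all edges at $p$ have equal length. Thus all edges have one length $l$. Finally, $2ml\ge2\pi$ and $ml\le\pi$. ∎

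### The boundary

Let $D_x:\bar\Delta\setminus\{x\}\to L_x$ give the initial direction of the geodesic from $x$. It is continuous and maps $\partial$ onto $L_x$. For $\xi,\eta\in\partial$ put
$$\angle_x(\xi,\eta)=d(D_x\xi,D_x\eta),\qquad F_x(\xi,\eta)=2(\xi|\eta)_x\ge0,$$
where $(\cdot|\cdot)_x$ is the Gromov product. The following are equivalent: $F_x(\xi,\eta)=0$; the geodesic $(\xi,\eta)$ contains $x$; $\angle_x(\xi,\eta)\ge\pi$. In this case we call $\xi,\eta$ *$x$-antipodal*.

If $x\notin A$, the loop $D_x|_{\partial A}$ is null-homotopic. If $x\in A$, it is homotopic to the embedded cycle $L_x(A)$ of directions tangent to $A$. Both facts follow by shrinking $\partial A$ inside $\bar A$.

The cross ratio of four distinct boundary points is the continuous extension of
$$[x,x';y,y']=d(x,y)+d(x',y')-d(x,y')-d(x',y).$$
From now on assume $\ell_{g_0}=\ell_{g_1}$. Then $X$ and $Y$ have the same cross ratio ([O2]; see [CL, §3]). Indeed, for independent hyperbolic elements $a,b\in\Gamma$,
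$$\ell(a^nb^n)-\ell(a^n)-\ell(b^n)\longrightarrow[a^+,b^+;b^-,a^-],$$
and pairs of fixed points are dense in $\partial\times\partial$.

It follows that for $x,y\in X\sqcup Y$ there is a unique continuous function $u_{xy}$ on $\partial$ with
$$F_y(\xi,\eta)-F_x(\xi,\eta)=u_{xy}(\xi)+u_{xy}(\eta)\qquad(\xi\ne\eta).\tag{1}$$
To see this, let $G=F_y-F_x$ and set $2u_{xy}(\xi)=G(\xi,\eta)+G(\xi,\zeta)-G(\eta,\zeta)$. Equality of cross ratios makes this independent of $\eta$ and $\zeta$.

We have $u_{xy}+u_{yz}=u_{xz}$. If $x,y$ lie in the same space, then $u_{xy}(\xi)=B_\xi(y)-B_\xi(x)$, where $B_\xi$ is a Busemann function, and $\max u_{xy}=d(x,y)$. In general, (1) gives
$$u_{xy}(\xi)+u_{xy}(\eta)\ \begin{cases}\ge0&\text{if $\xi,\eta$ are $x$-antipodal,}\\ \le0&\text{if $\xi,\eta$ are $y$-antipodal.}\end{cases}\tag{2}$$
Hence $\max u_{xy}=-\min u_{xy}$. This way of comparing points of the two spaces is taken from Biswas [Bi].

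We say that $x\in X$ *matches* $y\in Y$ if $u_{xy}\equiv0$.

**Lemma 2.3.** *If every point of $\partial$ has an $x$-antipode in the zero set of $u_{xy}$, then $x$ matches $y$.*

*Proof.* The first line of (2) gives $u_{xy}\ge0$, and $\max u_{xy}=-\min u_{xy}$. ∎

**Lemma 2.4.** *Suppose $x$ matches $y$.*

(a) *There is a homeomorphism $h:L_x\to L_y$ with $D_y=hD_x$ on $\partial$. Both $h$ and $h^{-1}$ preserve antipodality.*

(b) *The points $x,y$ lie in the same open cell of $\Delta$. If this cell is a vertex, $h$ preserves every edge and vertex of its link.*

(c) *If $x'$ matches $y'$, then $d_X(x,x')=d_Y(y,y')$. If also $x'\neq x$, then $h(D_xx')=D_yy'$.*

*Proof.* (a) Since $F_x=F_y$, the two antipodality relations on $\partial$ agree. By Lemma 2.1(a), the quotient maps $D_x$ and $D_y$ have the same fibres in $\partial$.

(b) The loop $D_x|_{\partial A}$ is essential exactly when $D_y|_{\partial A}$ is. So $x$ and $y$ lie in the same apartments, and (S) applies. At a vertex, $h$ is a graph isomorphism because all valences are at least $3$. The embedded cycles $h(L_x(A))$ and $L_y(A)$ are homotopic, hence equal. By (S), $h$ preserves each edge, and so each vertex.

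(c) We have $u_{xx'}=u_{yy'}$, which gives equality of the distances. Extend $[x,x']$ to a ray ending at $\xi$. Then $u_{yy'}(\xi)=-d_Y(y,y')$, so $y'\in[y,\xi)$. ∎

## 3. Nearly antipodal pairs

The first two lemmas hold in each of $X$ and $Y$.

**Lemma 3.1.** *For each $x$ there is $C$ such that, with $\epsilon=\max(0,\pi-\angle_x(\xi,\eta))$, we have $F_x(\xi,\eta)\ge\epsilon^2/C$. If $\epsilon\le\pi/2$, we also have $F_x(\xi,\eta)\le C\epsilon^2$.*

*Proof.* The upper bound follows from the CAT$(-1)$ angle comparison $e^{-(\xi|\eta)_x}\ge\cos(\epsilon/2)$.

For the lower bound, assume $\epsilon>0$. Take points $a,b$ on the two rays at a fixed small distance $r$ from $x$. Then $F_x(\xi,\eta)\ge2r-d(a,b)$. The points lie on the sides of a sector of angle $\pi-\epsilon$ made of chamber corners, whose curvature is bounded below. Comparison in polar coordinates with a sector of constant curvature gives $d(a,b)\le2r-\epsilon^2/C$. ∎

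**Lemma 3.2.** *Let $x$ be a vertex and $\sigma:[0,\pi]\to L_x$ a unit-speed shortest path. Suppose $\eta_n\to\eta$ and $\xi_n\to\xi$ in $\partial$, with*
$$D_x\eta_n=\sigma(\theta_n),\qquad D_x\xi_n=\sigma(\pi-r_n),$$
*where $\theta_n,r_n$ are positive and tend to $0$. Then, for some $\kappa>0$ depending only on $\sigma,\eta,\xi$,*
$$F_x(\eta_n,\xi_n)\sim\kappa(\theta_n+r_n)^2,\qquad F_x(\eta_n,\xi)\sim\kappa\theta_n^2,\qquad F_x(\eta,\xi_n)\sim\kappa r_n^2 .$$

*Proof.* Normalize Busemann functions to vanish at $x$. Let $\nu$ be the short geodesic from $x$ in direction $\sigma(\pi/2)$. We claim that for some $k>0$,
$$B_{\eta_n}(\nu(t))=-t\sin\theta_n+\tfrac12(k+o(1))t^2,\qquad B_\eta(\nu(t))=\tfrac12(k+o(1))t^2,\tag{3}$$
as $n\to\infty$ and $t\to0$ jointly.

Let $\rho_n,\rho$ be the rays from $x$ to $\eta_n,\eta$. Fix a large $R$ and put $\psi_n(t)=d(\nu(t),\rho_n(R))$. The function $s\mapsto d(\nu(t),\rho_n(s))^2-s^2$ is convex, equals $t^2$ at $0$, and has asymptotic slope $2B_{\eta_n}(\nu(t))$. Thus $\psi_n(t)^2\le R^2+t^2+2RB_{\eta_n}(\nu(t))$. With the triangle inequality, this gives
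$$0\le\psi_n(t)-R-B_{\eta_n}(\nu(t))\le t^2/(2R).\tag{4}$$

For large $n$, the segment $\rho_n((0,R])$ is close to $\rho$ and disjoint from it. So it contains no vertex and crosses edges transversally. List the chambers at $x$ along $\sigma$, from $\sigma(\pi/2)$ to $\sigma(0)$, followed by the further chambers crossed by this segment. Glue abstract copies of them in this order, each to the next along their common edge. The result is a CAT$(-1)$ disc $M$ mapping to $\Delta$, and $\nu$ and $\rho_n|_{[0,R]}$ lift to it. After splitting the sequence into finitely many subsequences, we may assume that $M$ is independent of $n$ and that the lifts converge to a lift of $\rho|_{[0,R]}$.

Extended to $\partial M$, the segment $\rho_n$ cuts $M$ into two convex parts. One contains $\nu$ and is disjoint from $\rho((0,R])$. For small $t>0$ and large $n$, the geodesic of $M$ from $\nu(t)$ to $\rho_n(R)$ lies in that part, misses $x$, and is close to $\rho([0,R])$. It therefore contains no vertex, and its image in $\Delta$ is a geodesic.

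We can thus compute $\psi_n$ with Jacobi fields. A normal Jacobi field and its derivative are continuous across an edge, because the edge is geodesic on both sides. Hence
$$\psi_n''=(1-\psi_n'^2)\,J'/J,$$
where $J''+KJ=0$ along the segment, $J$ vanishes at $\rho_n(R)$, and the quotient is evaluated at $\nu(t)$.

As $n\to\infty$ and $t\to0$, these segments converge to $\rho$ from one fixed side in $M$. The curvature $K$ along them converges boundedly almost everywhere, so $J'/J$ tends to a number $k_R\ge1$. Since $\psi_n'(0)=-\sin\theta_n$, we get $\psi_n'\to0$ and $\psi_n''\to k_R$. By (4),
$$\bigl|B_{\eta_n}(\nu(t))+t\sin\theta_n-\tfrac12k_Rt^2\bigr|\le t^2/R$$
for all large $n$ and all $t\le t_R$. Letting $n\to\infty$ gives $|B_\eta(\nu(t))-\frac12k_Rt^2|\le t^2/R$. As $R$ is arbitrary, $k=\lim_{t\to0}2B_\eta(\nu(t))/t^2$ exists, and $|k-k_R|\le2/R$ on each of the subsequences. This proves (3).

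The same expansions hold for $\xi_n$ and $\xi$, with a constant $k'$.

The geodesic $(\eta_n,\xi_n)$ misses $x$. Its image under $D_x$ therefore lies in the open $\pi$-ball about $D_x\eta_n$. This ball is a tree, so the image contains $\sigma(\pi/2)$. These geodesics converge to $(\eta,\xi)$, so a point with that direction tends to $x$, and hence lies on $\nu$. By (1) and (3),
$$F_x(\eta_n,\xi_n)=-\min_t\,(B_{\eta_n}+B_{\xi_n})(\nu(t))\sim\frac{(\theta_n+r_n)^2}{2(k+k')}.$$
The same argument applies to $(\eta_n,\xi)$ and $(\eta,\xi_n)$. ∎

The next lemma lets us enlarge a set on which $u_{vw}$ is constant.

**Lemma 3.3.** *Let $v\in X$ and $w\in Y$ be vertices, and put $u=u_{vw}$. Let $\alpha\subset\partial$ be a compact arc on which $u\equiv c$ and $D_w$ is non-constant. Suppose $u(\xi_0)=-c$, and every point near $\xi_0$ has a $v$-antipode in $\alpha$. Then $u\equiv-c$ near $\xi_0$.*

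*Proof.* By (2), $u\ge-c$ near $\xi_0$. Suppose $\xi_n\to\xi_0$ with $\delta_n:=u(\xi_n)+c>0$. On $\alpha$ we have
$$F_w(\cdot,\xi_0)=F_v(\cdot,\xi_0),\qquad F_w(\cdot,\xi_n)=F_v(\cdot,\xi_n)+\delta_n.\tag{5}$$
In particular, $\delta_n=\min_\alpha F_w(\cdot,\xi_n)$. Thus $\xi_0$ has a $w$-antipode in $\alpha$, while $\xi_n$ has none. So $r_n':=\angle_w(\xi_n,\xi_0)$ is positive and tends to $0$.

The set $T=D_w(\alpha)$ lies in the open $\pi$-ball about $D_w\xi_n$. It is therefore a non-degenerate finite tree, and distance from $D_w\xi_n$ attains its maximum on $T$ at a leaf. A leaf at distance exactly $\pi$ from $D_w\xi_0$ is at distance $\pi\pm r_n'$ from $D_w\xi_n$ for large $n$, and the sign must be minus. All other leaves are at distance less than $\pi$ from $D_w\xi_0$. Hence $\angle_w(\cdot,\xi_n)\le\pi-r_n'$ on $\alpha$ for large $n$. By Lemma 3.1,
$$\delta_n\ge r_n'^2/C.\tag{6}$$

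The tree $T$ lies in the closed $\pi$-ball about $D_w\xi_0$, and spheres in $L_w$ are finite. So not every point of $\alpha$ is antipodal to $\xi_0$. (By (5), this has the same meaning at $v$ and at $w$.) Choose a short subarc $\alpha_0$ with an endpoint $\eta_0$ that is its only point antipodal to $\xi_0$. On $\alpha_0$ we can write
$$D_v\eta=\sigma(\theta(\eta)),\qquad D_w\eta=\sigma'(\theta'(\eta)).$$
Here $\sigma\subset L_v$ and $\sigma'\subset L_w$ are shortest paths of length $\pi$ from the direction of $\eta_0$ to that of $\xi_0$. The continuous functions $\theta,\theta'$ vanish only at $\eta_0$.

For large $n$ we have $D_w\xi_n=\sigma'(\pi-r_n')$. Otherwise $\sigma'(r_n')\in T$ would be antipodal to $D_w\xi_n$. So Lemma 3.2 applies at $w$, with a constant $\kappa'$. Put $a_n=\kappa'r_n'^2$. Since $\delta_n\le F_w(\eta_0,\xi_n)\sim a_n$, (6) lets us assume $\delta_n/a_n\to\delta\in(0,1]$.

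Fix $\tau>0$, and choose $\eta_n\to\eta_0$ in $\alpha_0$ with $\theta'(\eta_n)=\tau r_n'$. By (5) and Lemma 3.2,
$$\frac{F_v(\eta_n,\xi_0)}{a_n}\to\tau^2,\qquad\frac{F_v(\eta_0,\xi_n)}{a_n}\to1-\delta,\qquad\frac{F_v(\eta_n,\xi_n)}{a_n}\to(1+\tau)^2-\delta.\tag{7}$$

*Case 1: $D_v\xi_n$ is interior to $\sigma$ for infinitely many $n$.* Lemma 3.2 at $v$ and (7) give
$$\sqrt{(1+\tau)^2-\delta}=\tau+\sqrt{1-\delta}.$$
Squaring gives $\delta=0$, a contradiction.

*Case 2: otherwise.* For large $n$, put $r_n=\angle_v(\xi_n,\xi_0)\ge0$. Then $\sigma(r_n)$ is antipodal to $D_v\xi_n$. So $\xi_n$ has a $v$-antipode $\zeta_n\in\alpha_0$ with $\zeta_n\to\eta_0$. We have $F_w(\zeta_n,\xi_n)=\delta_n\le F_w(\eta_0,\xi_n)$, so Lemma 3.2 gives $\theta'(\zeta_n)=o(r_n')$.

By (5) and Lemma 3.1, $\theta\le C\theta'$ on $\alpha_0$. Hence
$$\pi-\angle_v(\eta_n,\xi_n)\le\theta(\eta_n)+\theta(\zeta_n)\le C(\tau+o(1))r_n'.$$
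Lemma 3.1 and (7) now give $2\tau\le(1+\tau)^2-\delta\le C'\tau^2$, with $C'$ independent of $\tau$. This is false for small $\tau$. ∎

## 4. Recovering the singular vertices

**Proposition 4.1.** *Every singular vertex of $X$ matches the same vertex of $Y$.*

Fix a singular vertex $v\in X$. Choose open intervals $I,J$ inside edges of $L_v$ with $d(I,J)>\pi$. Let $U,V\subset\partial$ be their preimages under $D_v$.

**Lemma 4.2.** *For all but countably many $q\in J$, the following holds whenever $\eta\in U$ and $\xi\in\partial$ satisfies $D_v\xi=q$. The $Y$-geodesic from $\eta$ to $\xi$ has a last vertex $w=w(\eta,\xi)$, and:*

(a) *$u_{vw}$ is constant near $\eta$ and constant near $\xi$, with opposite values;*

(b) *if $\xi'$ is near $\xi$ and $D_w\xi'=D_w\xi$, then $D_v\xi'=q$.*

*Proof.* Write $b_\zeta(y)=u_{vy}(\zeta)$, which is a Busemann function on $Y$. Put
$$f(y)=\max_\zeta b_\zeta(y)=-\min_\zeta b_\zeta(y).$$
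Let $N$ be the set of $y\in Y$ for which all minimizers lie in $V$. It is open.

The set $N$ contains a tail of every ray ending at a point $\xi\in V$. Indeed, $b_\zeta(y)=b_\zeta(o)+d(o,y)-2(\zeta|y)_o$ for fixed $o\in Y$. Along the ray, this tends to $+\infty$ uniformly for $\zeta\notin V$, while $b_\xi(y)\to-\infty$.

Let $\eta\in U$. It is $v$-antipodal to all of $V$, so (2) gives $b_\eta=f$ on $N$. If $\zeta$ is any maximizer at $y\in N$, then $b_\zeta\le b_\eta$ near $y$, with equality at $y$. So $b_\zeta$ initially decreases at unit speed along $[y,\eta)$, and $D_y\zeta=D_y\eta$.

Now suppose $y\in N$ lies on a geodesic $(\eta,\xi)$ with $\eta\in U$. Then $\xi$ is $y$-antipodal to every maximizer. By (1), $\xi$ is a minimizer and is $v$-antipodal to every maximizer. Conversely, by (2), every $v$-antipode of $\xi$ is a maximizer. By Lemma 2.1(a),
$$D_v\xi\ \text{ depends only on } y.\tag{8}$$

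Let $Y_0$ consist of the vertices of $Y$, together with the endpoints $y$ of all segments $[w,y]$ such that:

* $w$ is a vertex, and the segment contains no other vertex;
* the segment has integer length;
* $D_wy$ is at distance exactly $\pi$ from $D_ww_1$ for some vertex $w_1$.

The set $Y_0$ is countable, since spheres in links are finite and a geodesic has finitely many continuations across an edge. Exclude the values $q$ that (8) associates with points of $Y_0\cap N$.

Let $\gamma$ be the $Y$-geodesic from $\eta$ to $\xi$, where $D_v\xi=q$ is not excluded. Then $\gamma$ misses $Y_0\cap N$, so a tail of $\gamma$ contains no vertex. Let $w$ be its last vertex. If $\gamma$ has no vertex, let $w$ be any point of $\gamma$ in an open chamber. Choose $y\in\gamma\cap N$ beyond $w$, at integer distance from $w$. The segment $[w,y]$ crosses edges transversally and contains no vertex except possibly $w$.

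We claim that $\angle_w(\eta,\xi)>\pi$. Suppose this angle equals $\pi$. Since $y\notin Y_0$, the ray $[w,\eta)$ has no vertex after $w$. Rotate its initial direction slightly towards $D_w\xi$, follow the same chambers for a long time, and extend to a ray. This produces $\eta_n\to\eta$ with $\angle_w(\eta_n,\xi)<\pi$.

For large $n$ we have $\eta_n\in U$, so $D_y\eta_n=D_y\eta$. A geodesic with this initial direction can leave $[y,w]$ before $w$ only by entering a different chamber at one of finitely many edge crossings. Since $[y,\eta_n)$ converges to $[y,\eta)$, it contains $w$ for large $n$. This contradicts $\angle_w(\eta_n,\xi)<\pi$ and proves the claim.

In particular, $w$ is a vertex. All pairs near $(\eta,\xi)$ are both $v$-antipodal and $w$-antipodal, so (1) gives (a). In (b), the ray $[w,\xi')$ contains $y$, by the same observation about edge crossings. So (8) gives $D_v\xi'=q$. ∎

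*Proof of Proposition 4.1.* Choose an apartment $A$ containing the chambers at $v$ that correspond to $I$ and $J$, and put $S=\partial A$. Choose any $p\in I$. Choose $q\in J$ as in Lemma 4.2, and also not a local extreme value of $D_v|_S$. Local extreme values, including non-strict ones, form a countable set. Let $S_p,S_q\subset S$ be the preimages of $p,q$. Near each point of $S_q$, the map $D_v|_S$ takes values on both sides of $q$.

For $(\eta,\xi)\in S_p\times S_q$, put $w=w(\eta,\xi)$. Let $\alpha\ni\eta$ and $\beta\ni\xi$ be the connected components of the corresponding level sets of $u_{vw}|_S$.

Suppose that, for some pair, $\alpha$ or $\beta$ is all of $S$. Then $u_{vw}=0$ on $S$ by Lemma 4.2(a). The loop $D_v|_S$ is essential, so it lies in no open $\pi$-ball. Thus every point of $\partial$ has a $v$-antipode in $S$. Lemma 2.3 shows that $v$ matches $w$, and Lemma 2.4 gives $w=v$.

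Assume therefore that $\alpha$ and $\beta$ are always proper closed arcs. We derive a contradiction. By Lemma 4.2(a), they contain $\eta$ and $\xi$ in their interiors, and $F_v=F_w$ on $\alpha\times\beta$.

*Step 1: $D_w$ is non-constant on both arcs.* For $\beta$, this follows from Lemma 4.2(b) and the choice of $q$.

If an endpoint of $\alpha$ made an angle greater than $\pi$ with $\xi$ at $v$, then Lemma 3.3, applied to the arc $\beta$, would make $u_{vw}$ constant near that endpoint. This is impossible. Since $\angle_v(\eta,\xi)>\pi$, there is therefore $\eta_1\in\alpha$ with $d(D_v\eta_1,q)=\pi$. By the choice of $q$:

$(*)$ Arbitrarily near any point of $S_q$ there are points of $S$ that are $v$-antipodal to $\eta$ but not to $\eta_1$.

Taking such a point in $\beta$ shows that $D_w\eta\ne D_w\eta_1$.

*Step 2: $w(\eta',\xi')=w$ for all $\eta'\in\alpha\cap S_p$ and $\xi'\in\beta\cap S_q$.* The $Y$-geodesics from $\eta'$, $\eta$ and $\eta_1$ to $\xi'$ all contain $w$. So they have the same last vertex $w'=w(\eta,\xi')$.

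Suppose $w'\ne w$. Then $D_{w'}\eta=D_{w'}\eta_1$. By (1) and Lemma 4.2(a),
$$u_{vw'}(\eta)=u_{vw'}(\eta_1)=-u_{vw'}(\xi'')$$
for all $\xi''$ near $\xi'$. By (1) again, such a point $\xi''$ is $v$-antipodal to both of $\eta,\eta_1$ or to neither. This contradicts $(*)$.

*Step 3: a parity argument.* By Step 2, every pair in $(\alpha\cap S_p)\times(\beta\cap S_q)$ determines the same arcs $\alpha,\beta$. So these product sets form a partition of the compact set $S_p\times S_q$ into relatively open sets. The partition is therefore finite. Moreover, the endpoints of each $\alpha$ lie outside $S_p$, and those of each $\beta$ lie outside $S_q$.

A relatively clopen subset $Z\subset S_p$ has a local degree $\deg Z\in\mathbb Z/2$. To compute it, cover $Z$ by finitely many disjoint arcs that map into $I$, miss $S_p\setminus Z$, and have endpoints outside $S_p$. Then count the arcs whose endpoints map to opposite sides of $p$. This degree is additive. Also $\deg S_p=1$, because $D_v|_S$ is homotopic to $L_v(A)$. The same holds over $q$. Summing over the partition gives
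$$1=\deg S_p\,\deg S_q=\sum\deg(\alpha\cap S_p)\,\deg(\beta\cap S_q).$$

Choose $\alpha,\beta$ with both degrees equal to $1$. Let $a,b$ be the reduced paths homotopic, relative to endpoints, to $D_v|_\alpha$ and $D_v|_\beta$. They pass through $p$ and $q$ respectively, and their images lie in $D_v(\alpha)$ and $D_v(\beta)$.

By Lemma 2.1(c), an endpoint of one of them, say $b$, is antipodal to an interior point of the other. By Lemma 2.1(b), every point near the corresponding endpoint of $\beta$ has a $v$-antipode in $\alpha$. Step 1 and Lemma 3.3 make $u_{vw}$ constant near that endpoint. This contradicts the definition of $\beta$. ∎

## 5. The intrinsic geometry of apartments

Let $\mathcal V$ be the set of vertices that are singular for at least one of $g_0,g_1$. By Proposition 4.1 and symmetry, each $z\in\mathcal V$ matches itself. Let $h_z$ be the homeomorphism of links given by Lemma 2.4.

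Each apartment $A$ has intrinsic length metrics $d_0^A,d_1^A$. Both are CAT$(-1)$ by the link condition. By Lemma 2.2, a geodesic of $A$ with no interior point in $\mathcal V$ is a geodesic of the building.

**Lemma 5.1.** *The metrics $d_0^A$ and $d_1^A$ agree on $\mathcal V\cap A$.*

*Proof.* Let $\hat A\to A$ be the simply connected cover branched with order $2$ over each point of $\mathcal V\cap A$. That is, $\hat A$ is the universal cover of the corresponding orbifold. It is a tessellated plane, and both lifted metrics $\hat d_0,\hat d_1$ are CAT$(-1)$.

Call a bi-infinite edge path a *wall* if it continues through the combinatorially opposite edge at every vertex. Its angle on each side is $\pi$ at an unbranched vertex and at least $2\pi$ at a branch point. So, for both metrics, each wall is a geodesic line bounding two convex half-planes.

At a branch point, $h_z$ lifts to a homeomorphism $\hat h$ between the two link circles that preserves each cell. An arc has length at least $\pi$ exactly when its projection to $L_z$ contains an antipodal pair. So $\hat h$ and $\hat h^{-1}$ preserve this property of arcs.

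We claim that, for distinct branch points $z,z'$ of $\hat A$, the two geodesics joining them have equal length, and their directions at each end correspond under $\hat h$. We use induction on the number of walls strictly separating $z$ from $z'$.

Suppose first that neither geodesic has an interior branch point. Then both project to geodesics of the building. By Lemma 2.4(c), their lengths agree and their projected directions correspond. A geodesic without interior branch points that starts along a wall stays on it. One that starts into an open half-plane stays there. So the open cell of the link containing its initial direction is determined by the position of $z'$ relative to the walls through $z$. This cell is the same for both metrics, and hence the lifted directions correspond.

Now suppose that one geodesic, say the $\hat d_0$-geodesic, has an interior branch point $y$. By convexity, a wall strictly separating $y$ from $z$, or $y$ from $z'$, strictly separates $z$ from $z'$.

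There is also a wall through $y$ strictly separating $z$ from $z'$. Indeed, the two directions at $y$ cut the link into arcs of length at least $\pi$. Each arc has a vertex in its interior, since chamber angles are less than $\pi$. Take such a vertex in the combinatorially shorter arc (either arc in case of a tie). Its opposite vertex is interior to the other arc, and the two determine the required wall.

So the induction hypothesis applies to $(z,y)$ and $(y,z')$. The two $\hat d_1$-geodesics meet at $y$ with angle at least $\pi$ on both sides. Their concatenation is therefore the $\hat d_1$-geodesic from $z$ to $z'$. This proves the claim.

Finally, $d_i^A$ is the minimum of $\hat d_i$ over lifts. ∎

For $\iota\in\mathcal I$, let $d_i^\iota$ be the pullback to $\Sigma$ of $d_i^{\iota(\Sigma)}$.

**Proposition 5.2.** *For every $\iota\in\mathcal I$, the metrics $d_0^\iota$ and $d_1^\iota$ define the same cross ratio on $\partial\Sigma$.*

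*Proof.* If $\mathcal V=\emptyset$, apartments are convex in $X$ and $Y$, and the assertion is immediate. Otherwise, by cocompactness, there is $R$ such that every chamber is within gallery distance $R$ of a chamber meeting $\mathcal V$.

We first show the following. Given a finite set $\mathcal K$ of chambers of $\Sigma$ and a neighbourhood $O\subset\bar\Sigma$ of an ideal point, we can change $\iota$, keeping it fixed on $\mathcal K$, so that some vertex in $O$ maps into $\mathcal V$.

Only finitely many walls separate two chambers of $\mathcal K$. Choose a chamber $c$ whose gallery $R$-neighbourhood lies in $O$ and misses these walls. Take a gallery $\iota(c)=C_0,\dots,C_k$, with $k\le R$ and $C_k$ meeting $\mathcal V$. Suppose $C_j$ is the image of a chamber within distance $j$ of $c$. Then $\mathcal K$ lies on one side of the wall through the edge that maps to $C_j\cap C_{j+1}$. By (E), we can keep that side fixed and make $C_{j+1}$ the image of a chamber within distance $j+1$ of $c$. Induction proves the statement.

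The metrics $d_i^\iota$ are uniformly quasi-isometric to $\mathbb H^2$. In a CAT$(-1)$ space, $e^{-(x|y)_o}$ satisfies the triangle inequality [NS]. Hence, given four distinct ideal points and $\varepsilon>0$, there are neighbourhoods $O_1,\dots,O_4$ of them in $\bar\Sigma$ such that $[\cdot,\cdot;\cdot,\cdot]$ varies by less than $\varepsilon$ on $O_1\times\dots\times O_4$, for all $\iota$ and $i$.

Choose $x_j\in O_j\cap\Sigma$. Choose $\mathcal K$ so large that their mutual distances, for both metrics, depend only on $\iota|_{\mathcal K}$. Apply the statement above four times, enlarging $\mathcal K$ each time. We obtain $\iota'$, equal to $\iota$ on the original $\mathcal K$, and vertices $z_j\in O_j$ with $\iota'(z_j)\in\mathcal V$.

By Lemma 5.1, $[z_1,z_2;z_3,z_4]$ is the same for $d_0^{\iota'}$ and $d_1^{\iota'}$. Comparing through $(x_1,\dots,x_4)$, the two ideal cross ratios for $\iota$ differ by at most $4\varepsilon$. ∎

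## 6. Averaging over apartments

### An invariant measure

The group $\Gamma\times W$ acts on $\mathcal I$ by post- and pre-composition. We use the natural uniform measure on $\mathcal I$ (compare [BCL] for affine buildings).

**Lemma 6.1.** *There is a $\Gamma\times W$-invariant Radon measure $\omega$ on $\mathcal I$ with $\omega\{\iota:\iota(c)=C\}=1$ for all chambers $c\subset\Sigma$ and $C\subset\Delta$.*

*Proof.* All embeddings below preserve Weyl distance. Let $\mathcal K$ be a finite gallery-convex set of chambers, and let $c'\notin\mathcal K$ be adjacent to it across an edge of type $s$. Then $\mathcal K$ lies on one side of the wall through that edge. By (E), an embedding of $\mathcal K$ has exactly $n_s-1$ extensions to $\mathcal K\cup\{c'\}$. Each of these extends to the finite convex hull of $\mathcal K\cup\{c'\}$. That extension is unique, because a minimal gallery is determined by its ends and its type.

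By induction, for finite convex sets $\emptyset\ne\mathcal K\subset\mathcal K'$, the number $N(\mathcal K,\mathcal K')$ of extensions is independent of the embedding of $\mathcal K$. These numbers are multiplicative along chains of inclusions. Passing through pairs of adjacent chambers shows that $N(\mathcal K):=N(\{c\},\mathcal K)$ is independent of $c\in\mathcal K$.

Give each cylinder with prescribed restriction to $\mathcal K$ the mass $1/N(\mathcal K)$. These masses are consistent and invariant, so they define $\omega$. ∎

### Liouville measure

Call a geodesic line in $(\Sigma,d_i^\iota)$ *regular* if it avoids all vertices. At a point that is not a vertex, all but countably many directions give regular lines.

Let $\lambda_i^\iota$ be the Liouville measure on oriented regular lines, viewed as a measure on pairs of ideal points. On lines crossing a geodesic segment at position $t$ and angle $\phi$, it is $|\sin\phi|\,dt\,d\phi$. This expression agrees on the two sides of an edge, so the usual construction applies. Lines with a prescribed endpoint form a null set.

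The lines separating $x$ from $y$ have measure $4d_i^\iota(x,y)$. If $s_x$ is the indicator that $x$ lies to the left of the line, it follows that
$$[x,x';y,y']=-\tfrac12\int(s_x-s_{x'})(s_y-s_{y'})\,d\lambda_i^\iota .$$
Let the four points tend to the endpoints of disjoint closed arcs $[a,a']$ and $[b,b']$ of $\partial\Sigma$. The lines contributing to the integral meet a fixed ball, so dominated convergence gives
$$\lambda_i^\iota([a,a']\times[b,b'])=\bigl|[a,a';b,b']\bigr|.$$
By Proposition 5.2, $\lambda_0^\iota=\lambda_1^\iota=:\lambda^\iota$. In particular, almost every line is regular for both metrics.

### Angles

We now adapt Otal's argument [O1]. Fix a chamber $c_0\subset\Sigma$ and a finite set $\mathcal C$ of representatives of the $\Gamma$-orbits of chambers. Put $\chi(\iota)=1/|\mathrm{Stab}_\Gamma\,\iota(c_0)|$ if $\iota(c_0)\in\mathcal C$, and $\chi(\iota)=0$ otherwise. Define finite measures on $\mathcal I\times c_0$ by
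$$d\mu_i=\chi(\iota)\,d\omega(\iota)\,d\mathrm{Area}_i^\iota(x).$$

Take $(\iota,x)$ and two $d_0^\iota$-directions $\phi,\phi'$ at $x$, making an angle $\theta\in(0,\pi)$. Almost surely, the corresponding lines are regular for both metrics. Their endpoints are linked, so the two $d_1^\iota$-lines also cross, at an angle $\Theta(\phi,\phi')\in(0,\pi)$.

**Lemma 6.2.** *We have $\Theta=\theta$ almost everywhere for $d\mu_0\,d\phi\,d\phi'$.*

*Proof.* Consider triples consisting of $\iota$ and two lines with linked endpoints. They carry the $\Gamma\times W$-invariant measure $d\omega\,d\lambda^\iota\,d\lambda^\iota$. In terms of the crossing point and directions for either metric,
$$d\lambda^\iota\,d\lambda^\iota=\sin(\text{angle})\,d\mathrm{Area}\,d\phi\,d\phi'.$$

Let $\chi_i$ be $\chi(\iota)$ times the indicator that the $d_i^\iota$-crossing point lies in $c_0$. The $\Gamma\times W$-translates of $\chi_i$ sum to $1$ almost everywhere. So a non-negative invariant function has the same integral against $\chi_0$ as against $\chi_1$. For measurable $\Phi\ge0$ this gives
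$$\int\Phi(\Theta)\sin\theta\,d\mu_0\,d\phi\,d\phi'=|\mu_1|\iint\Phi(\theta)\sin\theta\,d\phi\,d\phi'.\tag{9}$$
Taking $\Phi=1$ shows that $|\mu_1|=|\mu_0|$.

Put
$$G(\theta)=\int\bigl(\theta-\Theta(\phi,\phi+\theta)\bigr)\,d\phi\,d\mu_0 .$$
Supplementary angles give $G(\pi-\theta)=-G(\theta)$, so $\int_0^\pi G=0$.

Let $\theta_1,\theta_2,\theta_3>0$ have sum $\pi$. Consider the lines at $x$ with directions $\phi$, $\phi+\theta_1$ and $\phi+\theta_1+\theta_2$. The corresponding $d_1^\iota$-lines are either concurrent or bound a triangle. In the latter case, the three terms below are its interior angles. Hence
$$\Theta(\phi,\phi+\theta_1)+\Theta(\phi+\theta_1,\phi+\theta_1+\theta_2)+\Theta(\phi+\theta_1+\theta_2,\phi+\pi)\le\pi.\tag{10}$$
By CAT$(-1)$ comparison, equality holds only in the concurrent case. It follows that $G(\theta_1)+G(\theta_2)+G(\theta_3)\ge0$. Integrating over the simplex gives $\int_0^\pi(\pi-\theta)G(\theta)\,d\theta\ge0$. Since $\int_0^\pi G=0$,
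$$\int_0^\pi(\theta-\pi/2)\,G(\theta)\,d\theta\le0.\tag{11}$$

Now take
$$\Phi(\theta)=\int_{\pi/2}^\theta\frac{t-\pi/2}{\sin t}\,dt .$$
This function is non-negative and strictly convex, and $\Phi(\theta)\sin\theta$ is bounded. By (9) and (11),
$$\int\bigl[\Phi(\Theta)-\Phi(\theta)-\Phi'(\theta)(\Theta-\theta)\bigr]\sin\theta\,d\mu_0\,d\phi\,d\phi'=2\int_0^\pi(\theta-\pi/2)\,G(\theta)\,d\theta\le0 .$$
The bracket is non-negative and vanishes only where $\Theta=\theta$. ∎

### Proof of Theorem A

For $\mu_0$-almost every $(\iota,x)$, Lemma 6.2 gives equality in (10) for almost every triple of directions. Fix two generic directions, and let $y$ be the crossing point of their $d_1^\iota$-lines. By Fubini's theorem, almost every third line passes through $y$ and makes the same angles with these two lines as it does at $x$.

So there is a full-measure set $\Lambda$ of directions at $x$, invariant under $\phi\mapsto\phi+\pi$, with the following properties. Its lines are regular for both metrics. Their $d_1^\iota$-representatives pass through $y$, with the same mutual angles as at $x$.

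Identify $\Sigma$ with its image under $\iota$. Regular lines are geodesics of the building. Let $\xi(\phi)\in\partial$ be the endpoint in direction $\phi$, and put $u(\phi)=u_{xy}(\xi(\phi))$. By (1), $u(\phi+\pi)=-u(\phi)$ on $\Lambda$. For nearby $\phi,\phi'\in\Lambda$, (1) and Lemma 3.1 give
$$|u(\phi')-u(\phi)|=\bigl|(F_y-F_x)(\xi(\phi'),\xi(\phi+\pi))\bigr|\le C|\phi'-\phi|^2 .$$
Since $\Lambda$ is dense, $u$ is constant on $\Lambda$, and hence zero.

The zero set of $u_{xy}$ is compact, so $D_x$ maps it onto the circle $L_x$. By Lemma 2.3, $x$ matches $y$.

By Lemma 6.1 and $\Gamma$-invariance, a dense set of points of $X$ therefore match points of $Y$. By Lemma 2.4(c), matching defines a distance-preserving map on this set. It extends to an isometric embedding $\Psi:X\to Y$, and by continuity every $x$ matches $\Psi(x)$.

The match of a point is unique, so $\Psi$ is $\Gamma$-equivariant. Since $F_x=F_{\Psi(x)}$, it maps each geodesic line of $X$ onto the line of $Y$ with the same endpoints. These lines cover $Y$, so $\Psi$ is surjective. By Lemma 2.4(b), it maps each cell to itself.

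For a free action, the geodesic homotopy from the identity to $\Psi$ is equivariant and descends to $\Delta/\Gamma$. ∎
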